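\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CD}{\mathcal D}
\newcommand{\CS}{\mathcal S}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Veff}{V_{\rm eff}}
\newcommand{\Weff}{W_{\rm eff}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Log-gases with non-convex potential]{Log-gases with non-convex potential, large time behavior and uniform logarithmic-Sobolev inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the polynomial potentials for which the one-dimensional log-gas satisfies a logarithmic-Sobolev inequality uniformly in the number of particles. Convexity is replaced by a necessary and sufficient condition on the equilibrium density, which for the quartic double well holds exactly up to the phase transition.
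\end{abstract}

\section{Introduction}\label{intro}

Brownian particles with logarithmic repulsion were proposed by Dyson \cite{Dy} as a model for the motion of the eigenvalues of a random matrix. For $N$ particles confined by a potential $V$, the equations are
\begin{equation}\label{dyson}
dx_i=\sqrt{\frac2{\beta N}}\,dB_i-\frac12V'(x_i)\,dt+\frac1N\sum_{j\ne i}\frac{dt}{x_i-x_j},\qquad i=1,\dots,N.
\end{equation}
Throughout the paper $\beta>0$, and $V$ is a real polynomial of even degree $\ge2$ with positive leading coefficient. The steady state of \eqref{dyson} is the \emph{log-gas}, or $\beta$-ensemble. This is the probability measure on $\Omega_N=\{x_1<\dots<x_N\}$ given by
\begin{equation}\label{gas}
P_N=P_N^V=\frac{e^{-\CH_V(x)}}{Z_N^V}\,dx,\qquad
\CH_V(x)=\frac{\beta N}2\sum_iV(x_i)-\beta\sum_{i<j}\log(x_j-x_i).
\end{equation}
For $\beta=1$ (respectively $\beta=2$), $P_N$ is the law of the ordered eigenvalues of a real symmetric (respectively Hermitian) matrix $A$ with distribution
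\begin{equation}\label{matrix}
\mathbf P_N\propto e^{-\frac{\beta N}2\Tr V(A)}\,dA .
\end{equation}

The role of $V$ is best seen for large $N$. For a probability measure $\rho$ on $\R$, let
\[
U_\rho(x)=2\int\log|x-y|\,d\rho(y),\qquad
\CE_V(\rho)=\int V\,d\rho-\iint\log|x-y|\,d\rho(x)\,d\rho(y).
\]
Under $P_N$ the particles distribute themselves according to the minimizer $\mu_V$ of $\CE_V$, called the equilibrium measure. The mean field limit of \eqref{dyson} is the free Fokker--Planck equation \cite{BS}
\begin{equation}\label{free}
\partial_t\rho=\frac12\,\partial_x\big((V'-U_\rho')\rho\big).
\end{equation}
A standard example is the quartic potential
\begin{equation}\label{quartic}
V_c(x)=\frac{x^4}4+c\,\frac{x^2}2 .
\end{equation}
It has two wells as soon as $c<0$. The repulsion keeps the support of the equilibrium measure connected down to $c=-2$, where a phase transition occurs and the support splits.

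A basic question is whether \eqref{dyson} relaxes at a rate that does not depend on $N$. In terms of entropy, one asks for a constant $K$ such that, for all $N$ and all bounded Lipschitz functions $u$,
\begin{equation}\label{LS}
\Ent_{P_N}(u^2)\le K\,\CD(u),\qquad \CD(u):=\frac1N\int|\nabla u|^2\,dP_N .
\end{equation}
Here $\Ent_P(f)=\int f\log f\,dP-\int f\,dP\,\log\int f\,dP$. The large $N$ counterpart of \eqref{LS} is the \emph{free} logarithmic-Sobolev inequality
\begin{equation}\label{freeLS}
\CE_V(\rho)-\CE_V(\mu_V)\le K'\int(V'-U_\rho')^2\,d\rho .
\end{equation}

If $V''\ge\kappa>0$, inequality \eqref{LS} follows from the Bakry--Emery criterion \cite{BE} (see \cite{CL}). Under the same assumption, \eqref{freeLS} was proven by Biane \cite{Bi}, and by mass transportation in \cite{LP}.

Much less is known without convexity. Biane and Speicher \cite{BS} showed that deep wells prevent the convergence of \eqref{free} to $\mu_V$. For the potential \eqref{quartic} with $-2\le c<0$, convergence was conjectured by Li, Li and Xie \cite{LLX} and proven, without a rate, by Donati-Martin, Groux and Ma\"ida \cite{DGM}. Ma\"ida and Maurel-Segala \cite{MM} obtained a transport-entropy inequality for general potentials. It also holds in the presence of deep wells, and so it cannot imply \eqref{freeLS}. In their work on universality, Bourgade, Erd\H os and Yau \cite{BEY} avoided the problem by passing to a convexified measure.

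Uniform logarithmic-Sobolev inequalities are also the hypothesis behind the generation of chaos results of Rosenzweig and Serfaty \cite{RS}, who verified them in dimension one for uniformly convex confinement. The recent progress beyond convexity concerns the temperature scale at which entropy and energy are of the same order: see \cite{BBD} for regular interactions and \cite{Ro} for the planar Coulomb gas. At the temperature of \eqref{gas}, to our knowledge, the validity of \eqref{LS} has remained open even for the double well \eqref{quartic}.

We give a complete answer for polynomial potentials. For every $\beta>0$, each of the inequalities \eqref{LS} and \eqref{freeLS} holds \emph{if and only if}
\begin{equation}\label{cond}
\begin{gathered}
d\mu_V(x)=\frac1{2\pi}\,h(x)\sqrt{(b-x)(x-a)}\;\mathbf 1_{[a,b]}(x)\,dx\\
\text{for some $a<b$ and a polynomial $h$ which is positive on all of $\R$.}
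\end{gathered}
\end{equation}
The same condition characterizes the uniform inequality for the matrix models \eqref{matrix}. For the potential \eqref{quartic}, it means $c>-2$.

The guiding idea comes from the work of Furioli, Pulvirenti, Terraneo and Toscani \cite{FPTT} on Wright--Fisher type equations. To prove an inequality that the Bakry--Emery criterion does not give directly, they change the variable, apply the criterion to the transformed density, and carry the result back. Their substitution is $dy=dx/\sqrt{1-x^2}$. If $[a,b]=[-2,2]$, ours is determined near the support by
\begin{equation}\label{subst}
\sqrt{|y^2-4|}\,dy=h(x)\sqrt{|x^2-4|}\,dx .
\end{equation}
This map was introduced in random matrix theory by Shcherbina \cite{Sh} to prove universality (see also \cite{BFG}). She observed that it turns \eqref{gas} into a Gaussian ensemble, up to a quadratic form in the fluctuations. Two further points are needed here. Under \eqref{cond}, the map extends to a diffeomorphism of the whole line that leads to a uniformly convex potential. Moreover, the remaining quadratic form, which is neither bounded uniformly in $N$ nor small, can be controlled by the entropy production.

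Section \ref{sol} describes the steady states of \eqref{free}, and shows that \eqref{cond} excludes all of them except $\mu_V$. Section \ref{main} contains the characterization, its proof, and its consequences for the large time behavior. The quartic potential is treated in Section \ref{dist}, and Section \ref{concl} collects some final comments.

\section{Existence and properties of steady states}\label{sol}

The classical facts that we use are gathered in the following statement (see \cite[Chapter I]{ST} and \cite[Section 2.6]{AGZ}).

\begin{thm}[\cite{ST,AGZ}]\label{class}
Let $W:\R\to\R$ be continuous, with $W(x)/\log|x|\to\infty$ as $|x|\to\infty$.
\begin{enumerate}[1)]
\item $\CE_W$ has a unique minimizer $\mu_W$, and its support is compact. For some constant $\ell_W$, we have $W-U_{\mu_W}\ge\ell_W$ almost everywhere, with equality $\mu_W$-almost everywhere.
\item If $\rho$ has compact support, $U_\rho$ is continuous, and $W-U_\rho$ attains its minimum at every point of the support of $\rho$, then $\rho=\mu_W$.
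\item $N^{-2}\log Z_N^W\to-\frac\beta2\CE_W(\mu_W)$. Under $P_N^W$, the empirical measure $\frac1N\sum_i\delta_{x_i}$ converges weakly to $\mu_W$ in probability.
\end{enumerate}
\end{thm}

We call $\Veff=V-U_{\mu_V}-\ell_V$ the effective potential. For a smooth function $\varphi$ we write
\[
\varphi[x,y]=\frac{\varphi(x)-\varphi(y)}{x-y},\qquad
\CS_\rho(\varphi)=\int V'\varphi\,d\rho-\iint\varphi[x,y]\,d\rho(x)\,d\rho(y),
\]
with $\varphi[x,x]=\varphi'(x)$. A probability measure $\rho$ is a \emph{steady state} if $\CS_\rho(\varphi)=0$ for all $\varphi\in C_c^\infty(\R)$. Differentiating $\CE_V$ along the maps $x\mapsto x+t\varphi(x)$ shows that $\mu_V$ is a steady state.

The description of steady states by a quadratic equation goes back to \cite{BIPZ}. We include the proof in the form we need.

\begin{thm}\label{struct}
Let $\rho$ be a steady state. Then
\[
Q_\rho(x)=V'(x)^2-4\int V'[x,y]\,d\rho(y)
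\]
is a well defined polynomial, $U_\rho\in C^1(\R)$, and
\begin{equation}\label{dens}
d\rho=\frac1{2\pi}\sqrt{(Q_\rho)_-}\,dx,\qquad |V'-U_\rho'|=\sqrt{(Q_\rho)_+}.
\end{equation}
Condition \eqref{cond} holds if and only if $Q:=Q_{\mu_V}$ has no multiple real zero. In this case $\Veff=0$ on $[a,b]$, and
\begin{equation}\label{eff}
\Veff'(x)=\operatorname{sgn}(x-a)\,h(x)\sqrt{(x-a)(x-b)},\qquad x\notin[a,b].
\end{equation}
\end{thm}

\begin{proof}
Let $\chi$ be a smooth cut-off function, equal to one near the origin. Test $\rho$ with $x\chi(x/R)$, whose Lipschitz constant does not depend on $R$. Since $xV'$ is bounded below, Fatou's lemma gives $xV'\in L^1(\rho)$. By dominated convergence we can then take $\varphi(x)=(z-x)^{-1}$ with $z\notin\R$. Setting $G(z)=\int(z-x)^{-1}d\rho$, we obtain
\begin{equation}\label{quad}
(V'(z)-2G(z))^2=Q_\rho(z).
\end{equation}
Hence $G$ extends continuously to the closed upper half-plane, and Stieltjes inversion gives the first formula in \eqref{dens}. The density is H\"older continuous and has compact support. Therefore $U_\rho\in C^1$ and $U_\rho'(x)=2\operatorname{Re}G(x+i0)$, which gives the second formula.

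In particular $\Veff$ is continuous, nonnegative, and vanishes on the support of $\mu_V$. Suppose that $Q$ has no multiple real zero. Off the support $Q\ge0$, so any zero of $Q$ there would be multiple. Thus $\Veff'\neq0$ off the support. By Rolle's theorem the support has no gaps, and is an interval $[a,b]$. The only real zeros of $Q$ are then $a$ and $b$. By \eqref{quad} the non-real zeros have even multiplicity, so that $Q=(x-a)(x-b)h^2$ with $h>0$ on $\R$. This gives \eqref{cond} and \eqref{eff}.

Conversely, \eqref{cond} and \eqref{dens} force $Q=(x-a)(x-b)h^2$.
\end{proof}

By \eqref{eff}, condition \eqref{cond} contains more than the usual one-cut regularity. It also says that a single particle placed outside the support is always pushed back. This property alone rules out every other steady state. The proof is a maximum principle for distribution functions, in the spirit of the comparison principle of \cite{BDLL}.

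\begin{thm}\label{unique}
If \eqref{cond} holds, then $\mu_V$ is the only steady state.
\end{thm}

\begin{proof}
Let $\rho$ be a steady state, and set $q(x)=(\rho-\mu_V)((-\infty,x])$. By Theorem \ref{struct}, $q$ has compact support and a H\"older continuous derivative, and $V'=U_\rho'$ on the support of $\rho$. For $x$ in this support, an integration by parts gives
\begin{equation}\label{max}
\Veff'(x)=U_\rho'(x)-U_{\mu_V}'(x)=2\,{\rm p.v.}\!\int\frac{q(x)-q(y)}{(x-y)^2}\,dy .
\end{equation}
Suppose that $\max q>0$, and let $x_0$ be the leftmost maximum point. Since $q$ is locally nonincreasing off the support of $\rho$, the point $x_0$ belongs to this support. By \eqref{max} we have $\Veff'(x_0)>0$, and so $x_0>b$ by \eqref{eff}. But then $q(x_0)=\rho((-\infty,x_0])-1\le0$, a contradiction.

The same argument at the rightmost minimum point excludes $\min q<0$.
\end{proof}

\section{Uniform logarithmic-Sobolev inequalities and large time behavior}\label{main}

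We denote by $H(\nu,\gamma)=\int\log(d\nu/d\gamma)\,d\nu$ the relative entropy of two probability measures. Along \eqref{dyson}, the entropy relative to $P_N$ is dissipated at a rate proportional to $\CD(u)$, where $u^2$ is the density of the solution with respect to $P_N$. Inequality \eqref{LS} is therefore the bound that closes the entropy method. Our main result decides when it is available.

\begin{thm}\label{LS-theo}
Let $\beta>0$, and let $V$ be a polynomial of even degree $\ge 2$ with positive leading coefficient. The following are equivalent.
\begin{enumerate}[(i)]
\item There is $K<\infty$ such that \eqref{LS} holds for all $N\ge1$ and all bounded Lipschitz functions $u$ on $\Omega_N$.
\item There is $K'<\infty$ such that \eqref{freeLS} holds for all compactly supported probability measures $\rho$ with H\"older continuous density.
\item The equilibrium measure satisfies \eqref{cond}.
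\end{enumerate}
If (i) holds, one can take $K'=\beta K/8$ in (ii).
\end{thm}

\begin{rem}
The proof that (i) implies (ii) uses \eqref{LS} only along a subsequence. Hence, when \eqref{cond} fails, the best constant in \eqref{LS} tends to infinity with $N$.
\end{rem}

The consequence for the dynamics is immediate. By the solution of \eqref{dyson} we mean the diffusion associated with the closure of the Dirichlet form $\beta^{-1}\CD$, so that the particles are reflected at collisions when $\beta<1$.

\begin{thm}\label{decay}
Assume \eqref{cond}, and let $\nu(t)$ be the law of the solution of \eqref{dyson}. If $H(\nu(0),P_N)<\infty$, then for all $t>0$
\begin{gather*}
H(\nu(t),P_N)\le e^{-\frac{4t}{\beta K}}H(\nu(0),P_N),\\
\|\nu(t)-P_N\|_{L^1}\le e^{-\frac{2t}{\beta K}}\sqrt{2H(\nu(0),P_N)},
\end{gather*}
with $K$ independent of $N$.
\end{thm}

\begin{proof}
The first bound is the standard consequence of \eqref{LS} for a symmetric diffusion semigroup \cite[Theorem 5.2.1]{BGL}. The second follows from the Csisz\'ar--Kullback--Pinsker inequality.
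\end{proof}

The proof of Theorem \ref{LS-theo} rests on the following form of the convexity criterion.

\begin{thm}[Bakry--Emery \cite{BE}; see \cite{BL} for convex domains]\label{BE}
Let $d\gamma=e^{-\Psi}dx$ be a probability measure on a convex open subset of a Euclidean space, with $D^2\Psi\ge\lambda I$ and $\lambda>0$. Then, for every bounded Lipschitz function $u$,
\[
\Ent_\gamma(u^2)\le\frac2\lambda\int|\nabla u|^2d\gamma .
\]
\end{thm}

The logarithmic interaction is convex on $\Omega_N$. If $V''\ge\kappa>0$, we thus get \eqref{LS} with $K=4/(\beta\kappa)$. On the other hand, the interaction does not see translations, and the second derivative of $\CH_V$ in the direction $(1,\dots,1)$ is $\frac{\beta N}2\sum_iV''(x_i)$. So $\CH_V$ is not convex unless $V$ is. Treating the non-convex part of $V$ as a bounded perturbation would cost a factor $e^{CN^2}$.

\medskip
\noindent{\bf Proof of Theorem \ref{LS-theo}.}
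Steps 1--6 prove that (iii) implies (i), and Steps 7 and 8 close the circle. The letters $C$ and $c$ denote positive constants that depend only on $V$ and $\beta$.

Assume \eqref{cond}. Quadratic potentials are covered by Theorem \ref{BE}, so let $\deg V\ge4$. After an affine change of variable, $[a,b]=[-2,2]$. Then $d\mu_V=h\,d\sigma$, where $d\sigma=\frac1{2\pi}\sqrt{4-y^2}\,dy$ is the semicircle law.

\step{Step 1. The change of variable.}
The function $y^2/2-U_\sigma(y)$ equals a constant $\ell$ on $[-2,2]$, and its derivative is $\operatorname{sgn}(y)\sqrt{y^2-4}$ outside. We fix a smooth function $W$ such that, for some $\kappa>0$ and $R>3$,
\[
W''\ge\kappa\ \text{ on }\R,\qquad W(y)=\frac{y^2}2\ \text{ for }|y|\le3,\qquad W=\Veff+U_\sigma+\ell\ \text{ for }|y|\ge R .
\]
To see that $W$ exists, note that $W_\infty=\Veff+U_\sigma+\ell$ and its first two derivatives are asymptotic to those of $V$. Since $\deg V\ge 4$, for large $R$ we have $W_\infty''\ge1$ on $[R,\infty)$ and
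\[
3<\frac{W_\infty(R)-9/2}{R-3}<W_\infty'(R).
\]
This is the condition for a smooth interpolation on $[3,R]$ with positive second derivative. The negative half-line is treated in the same way.

The function $\Weff=W-U_\sigma-\ell$ vanishes on $[-2,2]$, is strictly convex on each of the two remaining half-lines, and equals $\Veff$ for $|y|\ge R$. By \eqref{eff}, there is a unique increasing homeomorphism $\omega$ of $\R$ such that
\begin{equation}\label{omega}
\begin{aligned}
\sigma([-2,\omega(x)])&=\mu_V([-2,x]) &&\text{for }|x|\le2,\\
\Weff(\omega(x))&=\Veff(x) &&\text{for }|x|\ge2 .
\end{aligned}
\end{equation}
Away from $\pm2$, it is smooth with positive derivative. On both sides of $2$, \eqref{omega} is the integrated form of \eqref{subst},
\[
\int_2^{\omega(x)}\sqrt{|y^2-4|}\,dy=\int_2^xh(t)\sqrt{|t^2-4|}\,dt .
\]
The right-hand side is $\operatorname{sgn}(x-2)|x-2|^{3/2}$ times a positive analytic function of $x$. The left-hand side has the same form in the variable $\omega$. Taking the signed power $2/3$ of both sides, we see that $\omega$ is analytic near $2$, with $\omega'(2)>0$. The same holds at $-2$.

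Thus $\omega$ is a smooth diffeomorphism, and $\omega(x)=x$ for $|x|\ge R$. It maps $\mu_V$ to $\sigma$, and $\Weff\circ\omega=\Veff$ on all of $\R$. With $M(x,x')=\log\omega[x,x']$, this last identity reads
\begin{equation}\label{cancel}
V(x)-W(\omega(x))=-2\int M(x,x')\,d\mu_V(x')+\text{const}.
\end{equation}
The kernel $M$ is smooth, and it vanishes when both $|x|$ and $|x'|$ exceed $R$. For $|x|\le R$, it is $O(1/|x'|)$ at infinity together with all its derivatives. Hence $M\in H^s(\R^2)$ for every $s$.

\step{Step 2. The comparison measure.}
Let $\gamma$ be the law of $(\omega^{-1}(y_1),\dots,\omega^{-1}(y_N))$, where $y$ has law $P_N^W$. Theorem \ref{BE} applies to $P_N^W$, and $\omega^{-1}$ is Lipschitz. Therefore
\begin{equation}\label{A}
\Ent_\gamma(u^2)\le\frac CN\int|\nabla u|^2\,d\gamma .
\end{equation}
We introduce the fluctuation field and its norms
\begin{gather*}
X=\sum_i\delta_{x_i}-N\mu_V,\qquad \hat X(t)=\int e^{itx}\,dX(x),\\
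\|X\|_s^2=\int_\R\frac{|\hat X(t)|^2}{(1+t^2)^s}\,dt .
\end{gather*}
Up to a constant factor, $\|\cdot\|_s$ is the norm of $H^{-s}(\R)$. For $s\ge2$ we have $\|\delta_x-\delta_{x'}\|_s\le C|x-x'|$. So, as a function on $\Omega_N$, $\|X\|_s$ is bounded by $CN$ and has Lipschitz constant at most $C\sqrt N$.

Computing the Jacobian, we find that $-\log(dP_N/d\gamma)$ is, up to a constant,
\[
\frac{\beta N}2\sum_i(V-W\circ\omega)(x_i)+\frac\beta2\sum_{i,j}M(x_i,x_j)+\Big(1-\frac\beta2\Big)\sum_i\log\omega'(x_i).
\]
By \eqref{cancel}, the first two terms complete a square. Thus $dP_N=Z^{-1}e^{-F}d\gamma$, where $Z$ is a normalization constant and
\[
F=\frac\beta2\iint M\,dX\,dX+\Big(1-\frac\beta2\Big)\int\log\omega'\,dX .
\]
Its derivatives are
\[
\partial_iF=\beta\int\partial_1M(x_i,x')\,dX(x')+\Big(1-\frac\beta2\Big)\frac{\omega''}{\omega'}(x_i).
\]
Now $M\in H^{14}(\R^2)$, $\log\omega'\in C_c^\infty(\R)$, and $\partial_1M(x,\cdot)$ is bounded in $H^7(\R)$ uniformly in $x$. Setting $T=\|X\|_7$, we obtain
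\begin{equation}\label{B}
|F|\le C(1+T^2),\qquad|\nabla F|^2\le CN(1+T^2),\qquad|\nabla T|^2\le CN .
\end{equation}

From now on, $u$ is a bounded Lipschitz function with $\int u^2dP_N=1$, and $d\nu=u^2dP_N$. Applying \eqref{A} to $ue^{-F/2}Z^{-1/2}$ and using \eqref{B}, we get
\begin{equation}\label{Hgamma}
H(\nu,\gamma)\le C\Big(1+\CD(u)+\int T^2\,d\nu\Big).
\end{equation}
The aim of the next three steps is to prove that
\begin{equation}\label{C}
\int T^2\,d\nu\le C\,(1+\CD(u)).
\end{equation}

\step{Step 3. A rough bound on the fluctuations.}
Let $\xi\in\Omega_N$ be the vector of the zeros of $y\mapsto\mathrm{He}_N(\sqrt N y)$, where $\mathrm{He}_N$ is the Hermite polynomial for the weight $e^{-t^2/2}$. The function $\psi(y)=\mathrm{He}_N(\sqrt Ny)e^{-Ny^2/4}$ solves
\[
\psi''+N^2\Big(1+\frac1{2N}-\frac{y^2}4\Big)\psi=0 .
\]
Since $\psi$ decays at infinity, its zeros lie where the coefficient is positive, so $|\xi_i|<3$. Sturm's comparison theorem, applied on consecutive intervals of length $N^{-1/2}$, gives
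\begin{equation}\label{sturm}
\sup_y\big|\#\{i:\xi_i\le y\}-N\sigma((-\infty,y])\big|\le C\sqrt N .
\end{equation}
Hermite's equation also yields $\sum_{j\ne i}(\xi_i-\xi_j)^{-1}=N\xi_i/2$, that is, $\nabla\CH_W(\xi)=0$. By convexity and an integration by parts,
\[
\frac{\beta\kappa N}2\int|y-\xi|^2\,dP_N^W\le\int(y-\xi)\cdot\nabla\CH_W(y)\,dP_N^W=N .
\]
Here and below there are no boundary terms, because the density belongs to $W^{1,1}(\Omega_N)$ and vanishes on $\partial\Omega_N$.

The function $y\mapsto e^{it\omega^{-1}(y)}$ has Lipschitz constant at most $C|t|$. The last bound and \eqref{sturm} then give $\int|\hat X(t)|^2d\gamma\le CNt^2$. Hence $\int\|X\|_2\,d\gamma\le C_0\sqrt N$ for a constant $C_0$. Let
\[
Y=\big(\|X\|_2-C_0\sqrt N\big)_+ .
\]
By Herbst's argument \cite[Section 5.4]{BGL}, inequality \eqref{A} and the Lipschitz bound on $\|X\|_2$ imply $\int e^{cY^2}d\gamma\le2$. The variational inequality for the entropy and \eqref{Hgamma} now give
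\begin{equation}\label{rough}
\int Y^2\,d\nu\le C\big(1+H(\nu,\gamma)\big)\le C\Big(1+\CD(u)+\int T^2\,d\nu\Big).
\end{equation}

\step{Step 4. Integration by parts.}
This step is a version of the loop equations \cite{Jo} for the measure $\nu$. Let $\varphi$ be a smooth real function such that
\[
[\varphi]:=\|\varphi\|_{C^2(\R)}+\|V'\varphi\|_{C^1(\R)}<\infty .
\]
Let $\hat\rho=\frac1N\sum_i\delta_{x_i}$ and $B_\varphi=N\CS_{\hat\rho}(\varphi)$. We claim that
\begin{equation}\label{loop}
\int B_\varphi^2\,d\nu\le C[\varphi]^2\,(1+\CD(u)).
\end{equation}
The vector field $\Phi=(\varphi(x_1),\dots,\varphi(x_N))$ satisfies
\[
\operatorname{div}\Phi-\Phi\cdot\nabla\CH_V=\Big(1-\frac\beta2\Big)\sum_i\varphi'(x_i)-\frac{\beta N}2B_\varphi .
\]
The function $B_\varphi$ is bounded, and $|\partial_iB_\varphi|\le[\varphi]$ for each $i$. Moreover $|\Phi|\le\sqrt N[\varphi]$. We integrate the divergence of $u^2B_\varphi\Phi\,e^{-\CH_V}$ over $\Omega_N$ and divide by $N$. This gives
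\[
\frac\beta2\int B_\varphi^2\,d\nu\le C[\varphi]\int|B_\varphi|\,d\nu+[\varphi]^2+\frac{2[\varphi]}{\sqrt N}\int|B_\varphi u|\,|\nabla u|\,dP_N ,
\]
and \eqref{loop} follows from the Cauchy--Schwarz inequality. It extends to complex $\varphi$ by linearity.

A first consequence is that macroscopic deviations produce a large amount of entropy: for every $\eps>0$ there is $C_\eps$, independent of $N$ and $u$, such that
\begin{equation}\label{macro}
N^2\,\nu\big(\|X\|_2>\eps N\big)\le C_\eps\,(1+\CD(u)).
\end{equation}
To prove this, let $\mathcal T$ be the set of smooth functions $\varphi$ for which $V'\varphi$ is constant outside a compact interval. Such functions have $[\varphi]<\infty$. Let $\bar\R=\R\cup\{\infty\}$. For $\varphi\in\mathcal T$, the function $V'\varphi$ is continuous on $\bar\R$, and $\varphi[x,y]$ extends continuously by zero to $\bar\R^2$. So $\rho\mapsto\CS_\rho(\varphi)$ is continuous on the compact space of probability measures on $\bar\R$.

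Suppose that $\CS_\rho(\varphi)=0$ for all $\varphi\in\mathcal T$. Take $\varphi(x)=(1-\chi(x/L))/V'(x)$, with $\chi$ a cut-off function, and let $L\to\infty$. The Lipschitz constant of $\varphi$ tends to zero, and we get $\rho(\{\infty\})=0$. Then $\rho$ is a steady state, and $\rho=\mu_V$ by Theorem \ref{unique}.

By dominated convergence, $\mu_V$ has an open neighborhood in which every probability measure on $\R$ satisfies $\|\rho-\mu_V\|_2\le\eps$. The complement of this neighborhood is compact. Hence there are $\varphi_1,\dots,\varphi_k\in\mathcal T$ and $\delta>0$ such that $\sum_j\CS_\rho(\varphi_j)^2\ge\delta$ on the complement. In particular,
\[
\delta N^2\,\mathbf 1_{\{\|X\|_2>\eps N\}}\le\sum_jB_{\varphi_j}^2 ,
\]
and \eqref{macro} follows from \eqref{loop}.

\step{Step 5. Proof of \eqref{C}.}
Since $\CS_{\mu_V}=0$, expanding $\hat\rho=\mu_V+X/N$ gives
\begin{equation}\label{expand}
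B_\varphi=\int\Xi\varphi\,dX-\frac1N\iint\varphi[x,y]\,dX(x)\,dX(y),
\end{equation}
where
\[
\Xi\varphi(x)=V'(x)\varphi(x)-2\int\varphi[x,y]\,d\mu_V(y).
\]
We invert $\Xi$ by the classical formula, as in \cite{Jo,BFG}, checking that it is valid on the whole line. Let $\Xi_0$ be the same operator for the pair $(x^2/2,\sigma)$. For $x>2$,
\begin{equation}\label{Xi0}
\Xi_0g(x)=\sqrt{x^2-4}\,g(x)+2\int\frac{g(y)}{x-y}\,d\sigma(y).
\end{equation}
By \eqref{eff} and \eqref{Xi0}, the polynomials $\Xi_0h$ and $V'$ coincide. A direct computation gives $\Xi\varphi-\Xi_0(h\varphi)=(V'-\Xi_0h)\varphi$. Therefore $\Xi\varphi=\Xi_0(h\varphi)$.

Next, let $\varpi$ be the arcsine law on $[-2,2]$. For every smooth $f$,
\begin{equation}\label{invert}
\Xi_0g=f-\int f\,d\varpi\quad\text{on }\R,\qquad\text{where } g(x)=\int f[x,y]\,d\varpi(y).
\end{equation}
Indeed, write $x=w+w^{-1}$ with $w>1$, and let $f(x)=w^n+w^{-n}$, $n\ge1$, be a Chebyshev polynomial. Then $g=(w^n-w^{-n})/(w-w^{-1})$, and the integral in \eqref{Xi0} equals $w^{-n}$. This proves \eqref{invert} for polynomials. The general case follows by $C^2$ approximation on compact intervals.

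Take $f(x)=e^{itx}$, and set $\varphi_t=g/h$. We have $\|g^{(j)}\|_\infty\le|t|^{j+1}$. Since $h$ has no real zero and $\deg h\ge2$, the function $1/h$ and all its derivatives belong to $L^2\cap L^\infty$. Using the equation $\Xi\varphi_t=f-\int f\,d\varpi$ to bound $V'\varphi_t$, we obtain
\[
[\varphi_t]+\|\varphi_t\|_{H^5}\le C(1+|t|)^6 .
\]
Finally, if $\varphi(x)=\int\alpha(\tau)e^{i\tau x}d\tau$, then
\[
\Big|\iint\varphi[x,y]\,dX\,dX\Big|=\Big|\int\alpha(\tau)\int_0^\tau\hat X(s)\hat X(\tau-s)\,ds\,d\tau\Big|\le C\|\varphi\|_{H^5}\|X\|_2^2 ,
\]
because the inner integral is at most $(1+\tau^2)^2\|X\|_2^2$ in modulus.

The measure $X$ has zero mass, so $\int\Xi\varphi_t\,dX=\hat X(t)$. Thus \eqref{expand} and \eqref{loop} give
\[
\int|\hat X(t)|^2\,d\nu\le C(1+|t|)^{12}\Big(1+\CD(u)+\frac1{N^2}\int\|X\|_2^4\,d\nu\Big).
\]
We integrate in $t$ against $(1+t^2)^{-7}$, and use the pointwise bound
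\[
\frac{\|X\|_2^4}{N^2}\le8C_0^4+\frac{8Y^4}{N^2}\le C+8\eps^2Y^2+CN^2\,\mathbf 1_{\{\|X\|_2>\eps N\}} .
\]
By \eqref{rough} and \eqref{macro},
\[
\int T^2\,d\nu\le C_\eps'\,(1+\CD(u))+C\eps^2\int T^2\,d\nu ,
\]
where $C$ does not depend on $\eps$. Since $T$ is bounded for each $N$, a small enough $\eps$ gives \eqref{C}.

\step{Step 6. Back to the original measure.}
This step uses only \eqref{A}, \eqref{B}, their consequence \eqref{Hgamma}, and \eqref{C}. We start from the identity
\[
\Ent_{P_N}(u^2)=H(\nu,\gamma)+\int F\,d\nu+\log Z .
\]
The first two terms on the right are at most $C(1+\CD(u))$ in modulus. Taking $u=1$ shows that $|\log Z|\le C$. By homogeneity, every bounded Lipschitz $u$ satisfies
\begin{equation}\label{defect}
\Ent_{P_N}(u^2)\le C_1\Big(\CD(u)+\int u^2\,dP_N\Big).
\end{equation}
We also have
\begin{equation}\label{compare}
\Big|\log\frac{dP_N}{d\gamma}\Big|\le C(1+T^2),\qquad\int T^2\,dP_N\le C .
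\end{equation}
It remains to remove the last term in \eqref{defect}. We do so by combining \eqref{defect} with a weak form of the Poincar\'e inequality, following the scheme of \cite{RW}.

Fix $\delta=e^{-C_1-1}<1/2$. We claim that
\begin{equation}\label{cap}
0\le g\le1,\quad P_N(g=0)\ge\delta,\quad P_N(g=1)\ge\delta\quad\Longrightarrow\quad\CD(g)\ge c
\end{equation}
for Lipschitz $g$. By \eqref{compare}, there is $L_0$, independent of $N$, with $P_N(T>L_0)\le\delta/2$. Again by \eqref{compare}, both $\{g=0,\,T\le L_0\}$ and $\{g=1,\,T\le L_0\}$ have $\gamma$-measure at least some $\delta'>0$, independent of $N$. For $L\ge L_0$, let $\theta=\min\{1,(2-T/L)_+\}$. The Poincar\'e inequality for $\gamma$, which follows from \eqref{A}, gives
\[
\delta'^2\le\Var_\gamma(\theta g)\le\frac CN\int\big(\theta^2|\nabla g|^2+|\nabla\theta|^2\big)\,d\gamma\le Ce^{CL^2}\CD(g)+\frac C{L^2}.
\]
Choosing $L$ so that the last term is at most $\delta'^2/2$ proves \eqref{cap}.

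Now let $f\ge0$ be bounded and Lipschitz, with $P_N(f=0)\ge1/2$. Let
\[
s=\inf\{r\ge0:P_N(f>r)\le\delta\}.
\]
If $s>0$, then $P_N(f\ge s)\ge\delta$, and \eqref{cap} applied to $\min\{f/s,1\}$ gives $s^2\le C\CD(f)$. The function $v=(f-s)_+$ vanishes outside a set of measure at most $\delta$. By Jensen's inequality,
\[
\Ent_{P_N}(v^2)\ge\log(1/\delta)\int v^2dP_N=(C_1+1)\int v^2dP_N ,
\]
so that \eqref{defect} yields $\int v^2dP_N\le C_1\CD(f)$. Since $f\le s+v$, we conclude that $\int f^2dP_N\le C\CD(f)$.

Applying this to the positive and negative parts of $u$ minus a median, we get $\Var_{P_N}(u)\le C\CD(u)$. Rothaus' lemma \cite[Lemma 5.1.4]{BGL} states that
\[
\Ent_{P_N}(u^2)\le\Ent_{P_N}\Big(\big(u-\textstyle\int u\,dP_N\big)^2\Big)+2\Var_{P_N}(u).
\]
Together with \eqref{defect}, this proves (i).

\step{Step 7. (i) implies (ii).}
We use the argument of Biane \cite{Bi}. Let $\rho$ be as in (ii), so that $U_\rho\in C^1$. Take a compact interval which contains the support of $\rho$ in its interior, and outside which $V\ge U_\rho$. Let $0\le\chi\le1$ be a cut-off function equal to one on this interval, and set
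\[
\varphi=\chi\,(U_\rho-V)\in C_c^1(\R),\qquad\tilde V=V+\varphi .
\]
Then $\tilde V\ge U_\rho$, with equality on the support of $\rho$. So $\rho=\mu_{\tilde V}$ by Theorem \ref{class}.

We apply \eqref{LS} to
\[
u^2=\frac{dP_N^{\tilde V}}{dP_N^V}=\frac{Z_N^V}{Z_N^{\tilde V}}\,e^{-\frac{\beta N}2\sum_i\varphi(x_i)} .
\]
By Theorem \ref{class}, as $N\to\infty$,
\[
\frac{\Ent_{P_N}(u^2)}{N^2}\to\frac\beta2\big(\CE_V(\rho)-\CE_V(\mu_V)\big),\qquad
\frac{\CD(u)}{N^2}\to\frac{\beta^2}{16}\int\varphi'^2\,d\rho .
\]
This is \eqref{freeLS} with $K'=\beta K/8$.

\step{Step 8. (ii) implies (iii).}
Suppose that \eqref{cond} fails. By Theorem \ref{struct}, $Q$ has a multiple real zero, which we place at the origin: $Q(x)=\lambda x^2+O(|x|^3)$.

We first note that $\lambda\ge0$. Otherwise, by \eqref{quad}, we would have $V'(z)-2G(z)=\pm i\sqrt{|\lambda|}\,z\,(1+o(1))$ near the origin in the upper half-plane. The density of $\mu_V$, which is $\frac1{2\pi}\operatorname{Im}(V'-2G)(x+i0)$, would then change sign. It follows from \eqref{dens} that, near the origin,
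\begin{equation}\label{degenerate}
|\Veff'(x)|\le C|x|,\qquad\frac{d\mu_V}{dx}\le C|x|^{3/2}.
\end{equation}

For small $r>0$, let $\sigma_r$ be the semicircle law rescaled to $[-2r,2r]$, and set
\[
\rho=(1-r^2)\mu_V+r^2\sigma_r .
\]
Since $\Veff\ge0$ and $U_{\mu_V}$ is continuous,
\begin{align*}
\CE_V(\rho)-\CE_V(\mu_V)&=\int\Veff\,d\rho-r^4\iint\log|x-y|\,d(\sigma_r-\mu_V)^{\otimes2}\\
&\ge r^4\Big(\log\frac1r-C\Big).
\end{align*}
On the other hand,
\[
V'-U_\rho'=\Veff'+r^2(U_{\mu_V}'-U_{\sigma_r}'),\qquad |U_{\sigma_r}'(x)|\le\frac C{r+|x|}.
\]
So $|V'-U_\rho'|\le Cr^2/|x|$ on the support of $\mu_V$, and $|V'-U_\rho'|\le Cr$ on $[-2r,2r]$. By \eqref{degenerate} we have $\int x^{-2}d\mu_V<\infty$. Therefore
\[
\int(V'-U_\rho')^2\,d\rho\le Cr^4 .
\]
Letting $r\to0$ contradicts \eqref{freeLS}.
\hfill$\square$

\medskip
The change of variable can also be applied to matrices. This gives the inequality for functions that depend on the eigenvectors as well.

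\begin{thm}\label{mat}
Let $\beta\in\{1,2\}$, and endow the matrices with the Hilbert--Schmidt norm. The measures \eqref{matrix} satisfy
\[
\Ent_{\mathbf P_N}(u^2)\le\frac KN\int|\nabla u|^2\,d\mathbf P_N
\]
for all bounded Lipschitz $u$, with $K$ independent of $N$, if and only if \eqref{cond} holds.
\end{thm}

\begin{proof}
By the Hoffman--Wielandt inequality, the ordered spectrum is a $1$-Lipschitz function of the matrix. So the stated inequality implies \eqref{LS}, and hence \eqref{cond}.

Conversely, assume \eqref{cond}, with the reductions made before Step 1. Let $\boldsymbol\gamma$ be the law of $\omega^{-1}(A)$, where $A$ has density proportional to $e^{-\frac{\beta N}2\Tr W(A)}$. By Klein's lemma \cite[Section 4.4]{AGZ}, the function $\Tr W(A)-\frac\kappa2\Tr A^2$ is convex. The map $A\mapsto\omega^{-1}(A)$ has the same Lipschitz constant as the scalar function $\omega^{-1}$. Hence $\boldsymbol\gamma$ satisfies \eqref{A}.

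Both $\mathbf P_N$ and $\boldsymbol\gamma$ are invariant under conjugation, and their spectra have laws $P_N$ and $\gamma$. Thus $d\mathbf P_N=Z^{-1}e^{-F}d\boldsymbol\gamma$, with $F$ evaluated on the spectrum, and \eqref{B} remains true.

Finally, given $u$, set
\[
\bar u(x)=\Big(\int u(O\operatorname{diag}(x)O^*)^2\,dO\Big)^{1/2},
\]
where $dO$ is the Haar measure of the orthogonal or unitary group. Then $\CD(\bar u)\le\frac1N\int|\nabla u|^2d\mathbf P_N$. Since $T$ depends only on the spectrum, \eqref{C} for $\bar u$ gives \eqref{C} for $u$. Step 6 now applies without changes.
\end{proof}

\begin{rem}
Let us compare Theorem \ref{LS-theo} with Theorem \ref{BE}. If $V$ is convex, it is classical that the support of $\mu_V$ is an interval, and that $h(x)=\int V'[x,y]\,d\varpi(y)$ with $\varpi$ the arcsine law of that interval \cite{Jo}. Then $h>0$ on $\R$. So Theorem \ref{LS-theo} covers all convex polynomials, including $V(x)=x^4$, for which Theorem \ref{BE} gives no bound. When $V''\ge\kappa>0$, Theorem \ref{BE} has the advantage of an explicit constant. Our constant depends on the compactness argument of Step 4.
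\end{rem}

\section{A distinguished case}\label{dist}

For the quartic potential \eqref{quartic}, the equilibrium measure is explicit (see, e.g., \cite{DGM}). If $c\ge-2$, then
\[
d\mu_{V_c}=\frac1{2\pi}\big(x^2+m\big)\sqrt{b^2-x^2}\;\mathbf 1_{[-b,b]}\,dx ,
\]
where
\[
b^2=\frac23\big(\sqrt{c^2+12}-c\big),\qquad m=\frac13\big(2c+\sqrt{c^2+12}\big).
\]
Here $m>0$ exactly when $c>-2$. If $c<-2$, the support has two components. Theorems \ref{LS-theo} and \ref{mat} therefore give the following.

\begin{thm}\label{quart}
Let $V=V_c$ and $\beta>0$. The uniform inequality \eqref{LS} and the free inequality \eqref{freeLS} hold if and only if $c>-2$. For $\beta\in\{1,2\}$, the same is true of the uniform inequality for the matrix model \eqref{matrix}.
\end{thm}

Thus the loss of convexity at $c=0$ does not affect the order of the relaxation time, which stays bounded in $N$ in the whole range $c>-2$.

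We also obtain a rate for the mean field equation. Inequality \eqref{freeLS} extends to compactly supported densities in $L^3$ by mollification, since the Hilbert transform is bounded on $L^3$. Consider a solution of \eqref{free} in this class, for $t\ge t_0$, which satisfies the energy identity
\[
\frac d{dt}\CE_V(\rho(t))=-\frac12\int\big(V'-U_{\rho(t)}'\big)^2\,d\rho(t)
\]
(see \cite{BS} for existence, regularity and this identity). Under \eqref{cond}, Gronwall's lemma gives
\[
\CE_V(\rho(t))-\CE_V(\mu_V)\le e^{-\frac{t-t_0}{2K'}}\big(\CE_V(\rho(t_0))-\CE_V(\mu_V)\big).
\]
For $-2<c<0$, the convergence proven in \cite{DGM} is therefore exponential.

\section{Conclusions}\label{concl}

For one-dimensional log-gases with polynomial potential, the uniform logarithmic-Sobolev inequality and its free analogue are both equivalent to the positivity of the polynomial $h$ on the real line. This positivity plays three roles in the proof. It makes the change of variable a global diffeomorphism onto a gas covered by the Bakry--Emery criterion. It excludes spurious steady states. It also makes the linearized equation invertible.

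We have not treated potentials that are not polynomials, and our constant is not explicit. In particular, the behavior of the best constant for the quartic model as $c\downarrow-2$, and its growth in $N$ at $c=-2$, remain to be determined.

\end{document}
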